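\documentclass[a4paper,fleqn,10pt]{article}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\renewcommand{\div}{{\rm div\,}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{{\bf J}}
\newcommand{\E}{{\bf E}}
\newcommand{\f}{{\bf f}}
\newcommand{\e}{{\bf e}}
\newcommand{\uin}{u^{\rm in}}
\newcommand{\Ex}{\mathcal{E}}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{On the Poisson-Nernst-Planck equations with size exclusion:\\
global regularity for arbitrary diffusivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the Poisson-Nernst-Planck equations with size exclusion, a degenerate or singular
cross-diffusion system for crowded electrolytes. The number of species, their diffusivities and
charges, and the space dimension are arbitrary. The Perron root of the matrix in the flux-force
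relations has flat level sets, and we deduce from this that saturated regions disappear instantly.
Normal ellipticity and a Liouville theorem then show that every weak solution is smooth for
positive times and converges exponentially to equilibrium. For continuous unsaturated initial data
the weak solution is unique. This gives global classical wellposedness without any smallness condition.
\end{abstract}

\section{Introduction}
The Nernst-Planck description of an electrolyte treats ions as points. Near a charged electrode or
inside a narrow pore it therefore predicts concentrations for which there is no room. The usual
remedy is to let the ions compete with the solvent for the available volume. Two models of this
kind are widely used: the modified Poisson-Nernst-Planck equations of Kilic, Bazant and
Ajdari \cite{KBA}, and the size-exclusion equations of Burger and co-workers \cite{BDPS,BSW}.
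In both, the gradient of each species drives all the others. At saturation, i.e.\ where the solvent
is displaced completely, the diffusion matrix becomes singular in the first model and degenerate in the second.

For the size-exclusion equations, global weak solutions are constructed in \cite{BDPS,ZJ,GJ}, and
\cite{BDPS} also gives wellposedness close to equilibrium. Uniqueness of weak solutions is known
if the diffusivities and the drifts of all species coincide \cite{ZJ,GJ}. Without this restriction
there are weak-strong uniqueness theorems for volume-filling systems, see \cite{HJ,GHJ}, but these
presuppose a regular solution. To our knowledge it has remained open since \cite{BDPS} whether
regular solutions exist globally for large data and unequal diffusivities, even for two uncharged
species. Saturation is singled out in \cite[Section~2.6]{BRZ} as an obstacle already for partial regularity.

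Theorem~1 below settles this question for both models in an isolated domain. For local existence we follow
Bothe's treatment \cite{Bothe} of the Maxwell-Stefan equations, where Perron-Frobenius theory and a
diagonal symmetrization locate the spectrum of the flux-force matrix and yield normal ellipticity.
Here this works only away from saturation. However, the Perron root itself measures the distance to
saturation, and its positive eigenvector provides test functions which keep this distance positive.

The closest regularity results are Bothe's recent theorems on global strong solutions of
Maxwell-Stefan systems with additive friction, with three components, or of affine Darken type
\cite{B1,B2,B3}. These concern different equations without the degeneracy at saturation.
H\"older continuity is obtained in \cite{B2} by De Giorgi's method from one-sided truncated entropies,
which are akin to those of Section~4. We obtain it from a Liouville theorem, proved by
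reducing the dimension of the range of a solution. Other borrowed tools are credited where they are used.

\section{Continuum Modeling of Crowded Electrolytes}
Let $\Omega\subset\R^N$, $N\ge1$, be a bounded connected open set with smooth boundary and outer normal
$\nu$. The spatial variable is $y$. The mixture consists of $n\ge1$ species of equal size with volume
fractions $u=(u_1,\dots,u_n)$, and of a solvent with fraction $u_0:=1-\sum_{i=1}^n u_i$.
Sums run from $1$ to $n$ unless indicated otherwise. We put
\[
\Sigma=\{u\in\R^n: u_0,u_1,\dots,u_n\ge0\},\qquad \Sigma_\delta=\{u\in\Sigma:u_0\ge\delta\}.
\]
The species balances in an isolated domain are
\begin{equation}\label{bal}
\partial_t u_i+\div\J_i=0,\qquad \J_i\cdot\nu_{|\partial\Omega}=0,\qquad u_{|t=0}=\uin .
\end{equation}
The fluxes are $\J_i=-D_i\,u_0^{1-\gamma}u_i\nabla\mu_i$ with constants $D_i>0$ and the electrochemical potentials
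$\mu_i=\ln(u_i/u_0)+V_i+z_i\phi$. Written out,
\begin{equation}\label{flux}
\J_i=-D_i\,u_0^{-\gamma}\big(u_0\nabla u_i-u_i\nabla u_0+u_0u_i\E_i\big),
\end{equation}
where
\begin{equation}\label{poisson}
\E_i=\nabla(V_i+z_i\phi),\qquad -\Delta\phi=\sum_i z_iu_i,\qquad
(\phi+\lambda_S\,\partial_\nu\phi)_{|\partial\Omega}=0 .
\end{equation}
The choice $\gamma=0$ gives the model of \cite{BDPS,BSW}, and $\gamma=1$ gives that of \cite{KBA}.
The numbers $z_i\in\R$ are the charges divided by the Debye length, and $\lambda_S\ge0$ is the thickness of
the Stern layer. The given potentials $V_i\in C^\infty(\bar\Omega)$ account for external forces, fixed
charges and applied voltages.

The linear map $u\mapsto\phi$ is bounded from $L^p$ to $W^2_p$ for $1<p<\infty$. Hence the $\E_i$ are
bounded by a fixed constant as long as $u\in\Sigma$. Sections~4 and~5 use nothing else about these fields.

We call a measurable $u:(0,T)\times\Omega\to\Sigma$ a \emph{weak solution} if
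\begin{itemize}
\item $u_0,\,u_0u_i\in L^2(0,T;H^1)$ in case $\gamma=0$, where $u_0\nabla u_i$ stands for
$\nabla(u_0u_i)-u_i\nabla u_0$;
\item $u_i,\,\ln u_0\in L^2(0,T;H^1)$ in case $\gamma=1$;
\item $u\in H^1(0,T;(H^1)')$, $u(0)=\uin$, and
$\langle\partial_tu_i,\varphi\rangle=\int_\Omega\J_i\cdot\nabla\varphi$ for all $\varphi\in H^1(\Omega)$ and a.e.\ $t$.
\end{itemize}
It is global if this holds for all $T<\infty$. No entropy inequality is required. For $\gamma=0$ the usual
regularity $\sqrt{u_0},\sqrt{u_0}\,u_i\in L^2(0,T;H^1)$ implies ours. The mean values $m_0,\dots,m_n$ of
$u_0,\dots,u_n$ over $\Omega$ are conserved.
\medskip

\noindent{\bf Example (Equal diffusivities).} For $\gamma=0$ and $\E_i=0$, summation of \eqref{bal} gives
\[
\partial_tu_0=\div(\bar D\nabla u_0-u_0\nabla\bar D),\qquad \bar D=\sum_iD_iu_i .
\]
If all $D_i$ agree, this is the heat equation. Then $u_0$ becomes smooth and positive, and each $u_i$
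solves a linear scalar equation. If the $D_i$ differ, the drift $\nabla\bar D$ contains
gradients over which there is no control near saturation.

\section{Spectrum of the Flux-Force Relations}
Put $\J_0=-\sum_i\J_i$. For $\gamma=0$ and $\E_i=0$, the relations \eqref{flux} read
\[
\J_i=-\sum_{j=0}^n f_{ij}(u_j\nabla u_i-u_i\nabla u_j),\qquad i=0,\dots,n,
\]
with $f_{i0}=f_{0i}=D_i$ and all other $f_{ij}=0$. These are the Maxwell-Stefan relations with
fluxes and gradients interchanged. The spectral gap $\min_{i\ne j}f_{ij}$ of \cite{Bothe} vanishes here
if $n\ge2$, so we repeat the analysis after elimination of the solvent.

Let $D={\rm diag}(D_i)$, $D_-=\min_iD_i$, $D_+=\max_iD_i$ and $\e=(1,\dots,1)$. For $u_0>0$ we have
$[\J_i]=-A(u)\nabla u-\f$ with
\[
A(u)=u_0^{1-\gamma}B(u),\qquad B(u)=D+u_0^{-1}(Du)\otimes\e,\qquad \f_i=u_0^{1-\gamma}D_iu_i\E_i .
\]
Below, $\beta\ge1$ denotes a common bound for $|\E_i|$ and $|\f|$.

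In the interior of $\Sigma$ the matrix $B$ has positive entries. By the Perron-Frobenius theorem, its
spectral radius is a simple eigenvalue, and it is the only one with a positive eigenvector.
With $x_i=D_iu_i/u_0$ and $X={\rm diag}(x_i)$, the symmetrization of \cite{Bothe} gives
$X^{-1/2}BX^{1/2}=D+\sqrt{x}\otimes\sqrt{x}$. By continuity it follows that
\begin{equation}\label{spec}
\sigma(B(u))\subset[D_-,\infty)\quad\mbox{ for all }u\in\Sigma\mbox{ with }u_0>0 .
\end{equation}
So the system is normally elliptic on $\Sigma_\delta$ for every $\delta>0$, also where species are absent.

The left eigenvectors can be computed. For $\lambda\notin\{D_1,\dots,D_n\}$ let
\[
\ell_i(\lambda)=\frac{\lambda}{\lambda-D_i},\qquad
w_\lambda(u)=\ell(\lambda)\cdot u-1=\sum_i\frac{D_iu_i}{\lambda-D_i}-u_0 .
\]
From $\ell_iD_i=\lambda(\ell_i-1)$ we get
\begin{equation}\label{left}
B(u)^{\sf T}\ell(\lambda)=\lambda\,\ell(\lambda)+\lambda\,\frac{w_\lambda(u)}{u_0}\,\e .
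\end{equation}
Thus $\lambda$ is an eigenvalue on the whole hyperplane $\{w_\lambda=0\}$, and the normal of this
hyperplane is a left eigenvector. For $\lambda>D_+$ this eigenvector is positive, so $\lambda$ is the Perron root.
Such a structure is familiar from hyperbolic systems of Temple type \cite{Temple}, in particular from
Langmuir chromatography \cite{RAA}. If $\E_i=0$, then \eqref{left} shows that $W=w_\lambda(u)$ satisfies
\begin{equation}\label{W}
\partial_tW=\lambda\,\div\big(u_0^{-\gamma}(u_0\nabla W-W\nabla u_0)\big).
\end{equation}
The same equation holds for $W=u_i$ with $\lambda=D_i$.
\medskip

\noindent{\bf Example (Two species).} For $D_1<D_2$ and $u$ in the interior of $\Sigma$, the eigenvalues of $B$ satisfy
$D_1<\lambda_1<D_2<\lambda_2$ and $\lambda_1\lambda_2=D_1D_2/u_0$. An upper bound for the Perron root
$\lambda_2$ is therefore equivalent to a lower bound for the solvent fraction.
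\medskip

The symmetrization breaks down at $u_i=0$. For energy estimates we use a regularized entropy, an idea
taken from \cite{BRZ}; a shifted entropy also appears in \cite{B4}.

\begin{lem}\label{ent}
For every $\delta>0$ there are $\kappa>0$ and a function $h$, smooth near $\Sigma_\delta$, such that
$h''(u)\ge\frac12I$ and $h''(u)\xi\cdot A(u)\xi\ge\kappa|\xi|^2$ for all $u\in\Sigma_\delta$ and $\xi\in\R^n$.
\end{lem}
\begin{pf}
Let $h=u_0\ln u_0+\sum_i(u_i+\epsilon)\ln(u_i+\epsilon)$ with $0<\epsilon\le1$, and let
$R={\rm diag}(u_i+\epsilon)$. Then
\[
h''=R^{-1}+u_0^{-1}\e\otimes\e,\qquad B=DRh''-\epsilon u_0^{-1}(D\e)\otimes\e .
\]
For $p=h''\xi$ we have $|R^{-1/2}\xi|^2\le\xi\cdot p$, hence $|\xi|\le\sqrt2\,|R^{1/2}p|$. Moreover
$\epsilon|p|\le\sqrt\epsilon\,|R^{1/2}p|$. Therefore
$p\cdot B\xi\ge(D_--C\sqrt\epsilon/\delta)|R^{1/2}p|^2$, and it suffices to take $\epsilon$ small.
\end{pf}

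\section{Separation from Saturation}
Let $u$ be a weak solution of \eqref{bal}, \eqref{flux} on $(0,T)$ with arbitrary bounded measurable fields $\E_i$,
and let $m_0\ge m>0$. In this section the constants $c,C>0$ depend only on $\Omega$, $D$, $\beta$ and $m$.

Fix an integer $s_0\ge0$ with $e^{s_0}\ge4D_+/m$. For $s\ge s_0$ and $\lambda=e^s$ consider the affine functions
\[
g_s(u)=\lambda\,w_\lambda(u)=\sum_i\ell_i(\lambda)D_iu_i-\lambda u_0 .
\]
Here $1\le\ell_i\le2$, so on $\Sigma$ the sum lies between $D_-(1-u_0)$ and $2D_+$. Furthermore,
\begin{equation}\label{ds}
-\partial_sg_s(u)=\lambda u_0+\sum_i\frac{\lambda D_i^2u_i}{(\lambda-D_i)^2}>0,
\end{equation}
and the last sum is at most $2D_+$. Define
\[
\theta(u)=\sup\big(\{s_0\}\cup\{s\ge s_0:g_s(u)>0\}\big)\in[s_0,\infty].
\]
This is the logarithm of the Perron root, truncated from below. It is continuous on $\Sigma$ and equals
$\infty$ exactly at saturation. The bounds above give, for $s\ge s_0$,
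\begin{equation}\label{theta}
\begin{split}
&\theta>s_0\ \Rightarrow\ u_0\le m/2,\qquad\quad
\theta\le s\ \Rightarrow\ u_0\ge D_-/(e^s+D_-),\\
&s_0<\theta<\infty\ \Rightarrow\ D_-/2\le e^\theta u_0\le2D_+ .
\end{split}
\end{equation}
By \eqref{ds} and \eqref{theta}, the positive parts $g_s^+$ are nonincreasing in $s$ and satisfy
\begin{align}
&g_s^+-g_{s'}^+\ge c\,(s'-s)\quad\mbox{ if }s\le s'\le\theta\le s+2,\label{g1}\\
&c\min\{(\theta-s)^+,1\}\le g_s^+\le C\,1_{\{\theta>s\}}.\label{g2}
\end{align}
The lower bound in \eqref{g2} follows from \eqref{g1} if $\theta<\infty$, and from $g_s\ge D_-$ if $\theta=\infty$.

For $s_0\le a<b\le a+1$ we put
\[
\eta(u)=\int_a^bg_s^+(u)\,ds,\qquad \Phi(t)=\int_\Omega\eta(u)\,dy,\qquad
\psi=\min\{(\theta(u)-a)^+,\,b-a\},
\]
and $S(t)=\{y:a<\theta(u(t,y))<b\}$. Superpositions like $\eta$ are known as entropies of the chromatography
equations; cf.\ \cite{JPP}. Their advantage here is that $\eta''$ has rank at most one. As a result, the fields
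$\E_i$ interact only with the gradient of the Perron root, which is also the one that is dissipated.

\begin{lem}\label{diss}
We have $\psi\in L^2(0,T;H^1)$. The function $\Phi$ has an absolutely continuous representative with
$\Phi(0)\le\int_\Omega\eta(\uin)$, and for every $K\ge1$
\begin{equation}\label{dPhi}
\Phi'\le e^{\gamma a}\big(-K\|\nabla\psi\|_{1}+CK^2|S|\big)\quad\mbox{ a.e.\ in }(0,T).
\end{equation}
The constant $C$ does not depend on $a$, $b$ or $K$.
\end{lem}
\begin{pf}
By \eqref{ds}, \eqref{theta} and the implicit function theorem, $\psi$ is a Lipschitz function of
$u\in\Sigma$. It is constant near $u_0=0$, hence it is also a Lipschitz function of
$(u_0,u_0u_1,\dots,u_0u_n)$. This gives $\psi\in L^2(0,T;H^1)$, with $\nabla\psi=0$ a.e.\ outside $S$.
On $S$ the solvent fraction is bounded below, so the usual chain rule applies there.

The function $\eta$ is convex, and
\[
p=\int_a^{a+\psi}e^s\ell(e^s)\,ds\in L^2(0,T;H^1)
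\]
is a subgradient of $\eta$ at $u$. As in \cite{AL}, we use
\[
p(t)\cdot\big(u(t+\tau)-u(t)\big)\le\eta(u(t+\tau))-\eta(u(t))\le p(t+\tau)\cdot\big(u(t+\tau)-u(t)\big).
\]
Integration over $\Omega$, division by $\tau$ and $\tau\to0+$ give $\Phi'=\langle\partial_tu,p\rangle\in L^1(0,T)$
in the sense of distributions. The second inequality, with $u=\uin$ for $t<0$, gives the bound on $\Phi(0)$.
Consequently,
\begin{equation}\label{dPhi0}
\Phi'=\int_S e^\theta\,\nabla\psi\cdot\sum_i\ell_i(e^\theta)\J_i\,dy .
\end{equation}
On $S$ we have $g_\theta(u)=0$. Differentiation yields $e^\theta\sum_i\ell_i\nabla u_i=\omega\nabla\psi$, where
$\omega=-\partial_sg_s|_{s=\theta}\in[c,C]$. By \eqref{left},
\[
\sum_i\ell_i\J_i=-u_0^{1-\gamma}\Big(\omega\nabla\psi+\sum_i\ell_iD_iu_i\E_i\Big)\quad\mbox{ on }S.
\]
Since $c\,e^{\gamma a}\le e^\theta u_0^{1-\gamma}\le Ce^{\gamma a}$ on $S$, we arrive at
$\Phi'\le e^{\gamma a}\int_S(-c|\nabla\psi|^2+C|\nabla\psi|)$. Young's inequality gives \eqref{dPhi}.
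\end{pf}

\begin{prop}\label{sep}
For every $\tau\in(0,1]$ there is $\delta>0$, depending only on $\tau$, $\Omega$, $D$, $\beta$ and $m$, such that
$u_0\ge\delta$ a.e.\ in $(\tau,T)\times\Omega$. If $\uin_0\ge\delta_0>0$, the same holds for $\tau=0$, with
$\delta$ depending also on $\delta_0$.
\end{prop}
\begin{pf}
By \eqref{theta}, $\psi$ vanishes on $\{u_0>m/2\}$, and this set has measure at least $m|\Omega|/2$.
We have $\eta\le C\psi$ by \eqref{g2}. The inequalities of H\"older and Sobolev-Poincar\'e therefore yield
\begin{equation}\label{SP}
\Phi\le C\,|\{\theta>a\}|^{1/N}\,\|\nabla\psi\|_1 .
\end{equation}

\emph{Step 1: high level sets are small.} Write $\eta_j,\Phi_j,S_j$ for the choice $a=j$, $b=j+1$ with an integer $j\ge s_0$.
For $j>s_0$ we have $\eta_{j-1}-\eta_j=\int_j^{j+1}(g^+_{s-1}-g^+_s)\,ds\ge0$. On $S_j$ the integrand is at least
$g_{s-1}^+-g_j^+\ge c(j+1-s)$, by \eqref{g1}. Hence $|S_j|\le C(\Phi_{j-1}-\Phi_j)$. Using \eqref{SP}, and
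\eqref{dPhi} with a fixed multiple of $K$, we obtain
\[
\Phi_j'\le e^{\gamma j}\big(-K\Phi_j+C_1K^2(\Phi_{j-1}-\Phi_j)\big)\quad\mbox{ for all }K\ge1 .
\]
Let $q=C_1K/(1+C_1K)$, and let $C_2=2D_+|\Omega|$, which bounds all $\Phi_j$. Since $e^{\gamma j}\ge1$, the functions
$C_2(e^{-Kt}+q^{j-s_0})$ satisfy the opposite differential inequalities. They dominate $\Phi_j$ for $t=0$ and
for $j=s_0$, hence everywhere by induction on $j$. With \eqref{g2} this gives
\begin{equation}\label{small}
|\{\theta>j+1\}|\le C\Phi_j(t)\le C(e^{-Kt}+q^{j-s_0}).
\end{equation}

\emph{Step 2: a higher level set is empty.} We use a De Giorgi iteration. Fix $j>s_0$, and for $k\ge0$ let
\[
a_k=j+1-2^{-k},\qquad t_k=\tau(1-2^{-k-1}),\qquad Y_k=\mathop{\rm ess\,sup}_{t_k<t<T}|\{\theta>a_k\}| .
\]
We may assume $Y_k>0$. Take $a=a_k$, $b=j+1$ and $K=1$ in \eqref{dPhi}. For $t\ge t_k$ we have $\Phi\le CY_k$ and, by \eqref{SP},
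\[
\Phi'\le e^{\gamma a}\big(-cY_k^{-1/N}\Phi+CY_k\big).
\]
For $t\ge t_{k+1}$ it follows that
\[
\Phi(t)\le CY_k\exp\big(-cY_k^{-1/N}(t-t_k)\big)+CY_k^{1+1/N}\le C\tau^{-1}2^kY_k^{1+1/N}.
\]
On the other hand, $\Phi\ge c\,4^{-k}|\{\theta>a_{k+1}\}|$ by \eqref{g2}. Thus
$Y_{k+1}\le C\tau^{-1}8^kY_k^{1+1/N}$ with $C$ independent of $j$, and so $Y_k\to0$ if $Y_0\le c\tau^N$.
By \eqref{small}, this condition is met if we choose first $K$ and then $j$ large. Hence $\theta\le j+1$ for $t>\tau$,
and \eqref{theta} gives the first assertion.

If $\uin_0\ge\delta_0$, enlarge $s_0$ so that $\theta(\uin)=s_0$. Then $\Phi(0)=0$ for all $a,b$. Both steps now
work with $t_k=0$, without the exponentially decaying terms and without the factor $\tau^{-1}$.
\end{pf}

\section{Regularity of Unsaturated Solutions}
Fix $\delta>0$. We now consider $\Sigma_\delta$-valued weak solutions of
\begin{equation}\label{sys}
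\partial_tu=\div(A(u)\nabla u+\f)
\end{equation}
in two situations. In the first, the domain is $\Omega$, the normal flux vanishes and $|\f|\le\beta$. In the second,
the equation holds on $(-\infty,0)\times\R^N$ with $\f=0$, and $\nabla u$ is square integrable on bounded sets.
We then speak of an \emph{ancient solution} and set $\Omega=\R^N$, $\beta=0$.
Constants may now depend on $\delta$.

Locally, $u\in L^2(H^1)$ and $\partial_tu\in L^2((H^1)')$. Let $h$ be as in Lemma~\ref{ent}. For
$a\in\Sigma_\delta$, the quantity $h(u|a)=h(u)-h(a)-h'(a)\cdot(u-a)$ is comparable to $|u-a|^2$. Testing with
$\zeta^2(h'(u)-h'(a))$ gives
\begin{equation}\label{cacc}
\frac{d}{dt}\int\zeta^2h(u|a)+\frac\kappa2\int\zeta^2|\nabla u|^2
\le C\int\big(|\nabla\zeta|^2+|\zeta\partial_t\zeta|\big)|u-a|^2+C\beta^2\int\zeta^2 .
\end{equation}
The Lipschitz weight $\zeta$ need not vanish on $\partial\Omega$. For $P=(t,y)$ with $y\in\bar\Omega$, let
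$Q_r(P)=(t-r^2,t)\times(B_r(y)\cap\Omega)$; we only use cylinders on which $u$ is defined.
With $u_{P,r}$ the mean value over $Q_r(P)$, define
\[
\Ex(P,r)=\Big(\frac1{|Q_r(P)|}\int_{Q_r(P)}|u-u_{P,r}|^2\Big)^{1/2}+\beta\sqrt r .
\]
H\"older norms refer to the parabolic distance. Two standard tools will be used repeatedly.
\medskip

\noindent{\bf Compactness.} Given solutions $u^k$, points $P_k=(t_k,y_k)$ and $a_k\in\Sigma_\delta$, consider
\begin{equation}\label{resc}
v^k(t,y)=\rho_k^{-1}\big(u^k(t_k+r_k^2t,\,y_k+r_ky)-a_k\big).
\end{equation}
In the first situation we assume $r_k\to0$ and $r_k/\rho_k\to0$, so that the rescaled $\f$ tends to zero uniformly.
Along a subsequence, the rescaled domains converge locally and smoothly to a set $H$ with $0\in\bar H$, which is
$\R^N$ or a half-space.

Suppose that $(v^k)$ is bounded in $L^2$ on the cylinder of radius $R$ at the origin. By \eqref{cacc} it is bounded in
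$L^\infty(L^2)\cap L^2(H^1)\subset L^{2+4/N}$ on smaller cylinders. The Aubin-Lions lemma applies away from
$\partial H$, and the bound in $L^{2+4/N}$ controls thin strips along $\partial H$. So a subsequence converges
strongly in $L^2$ on the smaller cylinders, with weakly convergent gradients, and we can pass to the limit in the
weak formulation. The limit has zero normal flux on $\partial H$. Since $A$ acts on the species index only, its even
reflection is a solution on the corresponding full cylinders.
\medskip

\noindent{\bf Schauder estimates.} Let $v$ be a weak solution of a linear system
$\partial_tv=\div({\sf A}(t,y)\nabla v+\f)$ in a cylinder, with zero normal flux on $\partial\Omega$.
Assume that ${\sf A}$ is uniformly positive definite and that ${\sf A},\f$ belong to the parabolic H\"older class
$C^{k+\alpha}$, where $k\ge0$ and $0<\alpha<1$. Then $v\in C^{k+1+\alpha}$ on smaller cylinders, up to their top and up to
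$\partial\Omega$, with norm at most $C(\|v\|_{L^2}+\|\f\|_{C^{k+\alpha}})$. See \cite{DZ} for $k=0$ and
\cite[Chapter~VII]{LSU} for $k\ge1$.

This applies to H\"older continuous solutions of \eqref{sys}. Indeed, by Lemma~\ref{ent} the constant change of
variables $v=h''(u(P))^{1/2}u$ makes the coefficient matrix positive definite near $P$; cf.\ \cite{B2}.
\medskip

We begin with a criterion of the type introduced by Giaquinta and Struwe \cite{GS}; see also \cite{BRZ}.

\begin{lem}\label{epsreg}
There are $\epsilon_0,\alpha\in(0,1)$ and $C$ such that $\Ex(P,r)\le\epsilon_0$ implies that $u$ is H\"older
continuous on the closure of $Q_{r/2}(P)$, with $r^\alpha[u]_{\alpha}\le C\,\Ex(P,r)$ there.
\end{lem}
\begin{pf}
We claim that there are $\sigma\in(0,\frac18)$ and $\epsilon_1>0$ such that
\[
\Ex(P,r)\le\epsilon_1\quad\Rightarrow\quad\Ex(P,\sigma r)\le\tfrac12\Ex(P,r).
\]
If this fails for a given $\sigma$, there are counterexamples with $0<\rho_k:=\Ex(P_k,r_k)\to0$. Use \eqref{resc}
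with $a_k=u^k_{P_k,r_k}$, where we may assume $a_k\to a$. In the first situation $\sqrt{r_k}\le\rho_k$, so the
compactness argument applies. The limit $v$ solves $\partial_tv=A(a)\Delta v$ on $(-\frac14,0)\times B_{1/2}$, and
$\|v\|_{L^2}\le C$. Its oscillation on the cylinder of radius $\sigma$ is therefore at most $C\sigma$. Hence
\[
\limsup_{k\to\infty}\Ex(P_k,\sigma r_k)/\rho_k\le C\sigma+\sqrt\sigma
\]
with $C$ independent of $\sigma$. For small $\sigma$ this is a contradiction.

For $P'$ in the closure of $Q_{r/2}(P)$ we have $\Ex(P',r/2)\le C\Ex(P,r)$. If $\epsilon_0$ is small, iteration of the
claim gives $\Ex(P',\rho)\le C(\rho/r)^\alpha\Ex(P,r)$ for all $\rho\le r/2$. Campanato's criterion finishes the proof.
\end{pf}

It is classical that such a criterion reduces regularity to a Liouville property; in the Maxwell-Stefan context a
reduction to ancient solutions is used in \cite{B4}. The point is to prove this property without smallness, and
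here the hyperplanes of Section~3 enter again.

\begin{prop}\label{liou}
Every ancient solution with values in $\Sigma_\delta$ is constant.
\end{prop}
\begin{pf}
Suppose not. Among all nonconstant ancient solutions choose $u$ such that the closed convex hull $\mathcal C$ of its
essential range has the least possible dimension.

\emph{Step 1: a supporting hyperplane.} We find an affine function $w$ with
$\min_{\mathcal C}w=0<\max_{\mathcal C}w$, and some $\lambda>0$, such that $W=w(\tilde u)$ solves \eqref{W} for
every ancient solution $\tilde u$ with values in $\mathcal C$.

If some coordinate $u_i$ vanishes somewhere on $\mathcal C$, but not identically, take $w=u_i$. Otherwise we omit all
species which vanish identically on $\mathcal C$. The remaining ones are positive on $\mathcal C$. Let
$d_1<\dots<d_l$ be the distinct values of their diffusivities, and $d_{l+1}=\infty$. At each point of $\mathcal C$, the
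function $\lambda\mapsto w_\lambda$ decreases strictly on $(d_k,d_{k+1})$ and has exactly one zero $\lambda_k$ there.
These zeros are continuous on $\mathcal C$. Comparing zeros, poles and the value at infinity, we see that
\[
w_\lambda=-u_0\prod_{k=1}^l\frac{\lambda-\lambda_k}{\lambda-d_k}.
\]
At $\lambda=0$ the left-hand side equals $-1$, so $u_0=\prod_kd_k/\lambda_k$.

If all $\lambda_k$ were constant on $\mathcal C$, then $u_0$ would be constant. Each $u_i$ would be a bounded
ancient solution of a heat equation, hence constant, which is excluded. So some $\lambda_k$ is not constant, and
$w=w_\lambda$ with $\lambda=\min_{\mathcal C}\lambda_k$ has the required properties.

\emph{Step 2: a solution touching the hyperplane.} Since $w$ is affine, the essential infimum of $w(u)$ is zero.
Choose Lebesgue points $P_k=(t_k,y_k)$ of $u$ with $w(u(P_k))\to0$. The function $r\mapsto\Ex(P_k,r)$ is continuous and
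tends to zero as $r\to0$.

It cannot stay below $\epsilon_0$ for all $r$. Otherwise Lemma~\ref{epsreg} with $r\to\infty$ shows that $u$ equals a
constant $a$ for $t<t_k$. Then \eqref{cacc} with $\zeta=e^{-|y|}$, which is admissible by approximation, and Gronwall's
lemma give $u=a$ at all later times as well.

Hence there are $r_k>0$ with $\Ex(P_k,r_k)=\epsilon_0$. A subsequence of the functions $u(t_k+r_k^2t,y_k+r_ky)$
converges in $L^2$ on bounded sets to an ancient solution $u^*$ with values in $\mathcal C$. It satisfies
$\Ex(0,1)=\epsilon_0$ and is therefore not constant. By Lemma~\ref{epsreg} the convergence is uniform on the closure of
$Q_{1/2}(0)$. Thus $W=w(u^*)\ge0$ vanishes at the origin. By the Schauder estimates, $u^*$ is smooth on
$(-\frac14,0]\times B_{1/2}$. The strong maximum principle for \eqref{W} gives $W=0$ on $Q_{1/2}(0)$.

\emph{Step 3: $W$ vanishes everywhere.} Outside this cylinder no regularity of $u^*$ is known, so we use Moser's
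logarithmic test function. Equation \eqref{W} has the form $\partial_tW=\div({\sf a}\nabla W+W{\bf b})$, with
$c\le{\sf a}\le C$ and ${\bf b}$ square integrable on bounded sets. Let $L_\epsilon=\ln(1+W/\epsilon)$ and
$\zeta\in C_c^\infty(\R^N)$. Testing with $\zeta^2/(W+\epsilon)$ gives
\[
\frac d{dt}\int\zeta^2L_\epsilon\ge c\int\zeta^2|\nabla L_\epsilon|^2-C\int\big(|\nabla\zeta|^2+\zeta^2|{\bf b}|^2\big).
\]
As $\epsilon\to0$, the functions $L_\epsilon/|\ln\epsilon|$ converge boundedly to $\chi=1_{\{W>0\}}$. Integration in time shows that
$\iint\zeta^2|\nabla L_\epsilon|^2=O(|\ln\epsilon|)$ on bounded intervals. Hence $\nabla\chi=0$, i.e.\ $\chi=\chi(t)$.
Dividing the inequality by $|\ln\epsilon|$ shows that $\chi$ is nondecreasing. Since $\chi=0$ on $(-\frac14,0)$, we get $W\equiv0$.

So the nonconstant solution $u^*$ takes its values in $\mathcal C\cap\{w=0\}$. This convex set has smaller dimension than
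$\mathcal C$, a contradiction.
\end{pf}

\begin{prop}\label{hold}
Let $u$ be a $\Sigma_\delta$-valued weak solution of \eqref{bal}, \eqref{flux} on $(0,T)\times\Omega$, and let $\tau>0$. Then
the $C^\alpha$-norm of $u$ on $[\tau,T]\times\bar\Omega$ is bounded in terms of $\tau$, $\delta$, $\beta$, $D$ and $\Omega$.
\end{prop}
\begin{pf}
By Lemma~\ref{epsreg} it suffices to find $r<\sqrt\tau$ such that $\Ex((t,y),r)\le\epsilon_0$ for all such solutions, all
$t\ge\tau$ and all $y\in\bar\Omega$. If there is none, we have solutions $u^k$, points $P_k$ and $r_k\to0$ with
$\Ex(P_k,r_k)>\epsilon_0$. Use \eqref{resc} with $\rho_k=1$ and $a_k=0$. After reflection, the limit is an ancient solution,
hence constant. The strong convergence then gives $\Ex(P_k,r_k)\to0$ along a subsequence, a contradiction.
\end{pf}

\section{Wellposedness of the Size-Exclusion Equations}
We return to the coupled problem. Its free energy is
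\[
\mathcal F(u)=\int_\Omega\Big(G(u)+\sum_i\big(V_i+\tfrac12z_i\phi\big)u_i\Big)dy,\qquad G(u)=\sum_{i=0}^nu_i\ln u_i,
\]
and the $\mu_i$ are the variational derivatives of $\mathcal F$. The preceding estimates lead to the main result.

\begin{theo}
Let $N,n\ge1$, and let $\Omega\subset\R^N$ be a bounded domain with smooth boundary. Let $\gamma\in\{0,1\}$, $D_i>0$,
$z_i\in\R$, $\lambda_S\ge0$ and $V_i\in C^\infty(\bar\Omega)$. Let $\uin:\Omega\to\Sigma$ be measurable with positive mean
values $m_0,\dots,m_n$. Then the following holds for \eqref{bal}--\eqref{poisson}.
\begin{enumerate}[label=(\alph*)]
\item Every global weak solution is smooth on $(0,\infty)\times\bar\Omega$. For all $\tau>0$ and $k\ge0$ there is $C$ such that
\[
\min_{0\le i\le n}u_i(t,\cdot)\ge1/C\quad\mbox{ and }\quad\|u(t)\|_{C^k(\bar\Omega)}\le C\qquad\mbox{ for }t\ge\tau .
\]
\item There exists a global weak solution.
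\item If $\uin\in C(\bar\Omega;\Sigma)$ and $\uin_0>0$ on $\bar\Omega$, the weak solution is unique. It is continuous on
$[0,\infty)\times\bar\Omega$, hence a global classical solution.
\item $\mathcal F$ has a unique minimizer $u^\infty$ among the states with these mean values. For every $k\ge0$ there
are $C,\omega>0$ such that every global weak solution satisfies
\[
\|u(t)-u^\infty\|_{C^k(\bar\Omega)}\le Ce^{-\omega t}\qquad\mbox{ for }t\ge1 .
\]
\end{enumerate}
The constants in (a) and (d) depend on the solution only through $m_0,\dots,m_n$.
\end{theo}

\noindent{\bf Proof of (a).} The fields \eqref{poisson} are bounded by a fixed constant. Propositions~\ref{sep}
and~\ref{hold} give a lower bound for $u_0$ and a H\"older bound for $u$, uniformly for $t\ge\tau$. The map
$u\mapsto\nabla\phi$ is independent of time, and it is bounded on $C^k(\bar\Omega)$ and $C^{k+\alpha}(\bar\Omega)$ for every
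$k$. So $\f$ belongs to each parabolic class $C^{k+\alpha}$ to which $u$ belongs. Repeated use of the Schauder estimates
on time intervals of fixed length bounds all derivatives of $u$.

For $i\ge1$, the function $u_i$ now solves a linear scalar parabolic equation with smooth coefficients, and the boundary
condition gives $\partial_\nu u_i=0$ wherever $u_i=0$. Since $m_i>0$, the strong maximum principle and Hopf's lemma
exclude zeros. If there were no uniform lower bound for $t\ge\tau$, time translates of solutions would converge smoothly
to a solution with the same mean values for which $u_i$ has a zero. This has just been excluded.
\medskip

\noindent{\bf Proof of (b).} First let the $\E_i$ be smooth and independent of time, and let the initial value be smooth with
values in the interior of $\Sigma$. Let $\mathcal O$ be the open set of all $u\in\R^n$ such that $u_0>0$ and
$\sigma(A(u))$ lies in the open right half-plane. By \eqref{spec} it contains every $\Sigma_\delta$.

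We use Amann's theorem on normally elliptic quasilinear systems with no-flux conditions \cite{Amann}. For $p>\max\{N,2\}$ it
provides a maximal solution $u\in C([0,t^+);W^1_p(\Omega;\mathcal O))$, which is smooth for $t>0$. Moreover,
$t^+=\infty$ if the orbit is relatively compact in $W^1_p(\Omega;\mathcal O)$. As in (a), the $u_i$ stay positive.
Proposition~\ref{sep} confines $u$ to some $\Sigma_\delta$. Proposition~\ref{hold} and the Schauder estimates bound $u(t)$ in
$C^{1+\alpha}(\bar\Omega)$ away from $t=0$. Hence $t^+=\infty$.

Now approximate $\uin$ in $L^2$ by such initial values. Construct $u^k$ successively on the intervals $[j/k,(j+1)/k]$, using on each of
them the fields \eqref{poisson} computed from $u^k(j/k)$. These fields are bounded independently of $k$. Testing with
$\ln(u_i/u_0)$, and using the identity
\[
\sum_iu_i\Big|\nabla\ln\frac{u_i}{u_0}\Big|^2=\sum_i\frac{|\nabla u_i|^2}{u_i}+(1+u_0)|\nabla\ln u_0|^2,
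\]
we obtain for $u=u^k$
\[
\int_0^T\!\!\int_\Omega u_0^{1-\gamma}\big(|\nabla u|^2+|\nabla\ln u_0|^2\big)\le C(1+T).
\]
This bounds the fluxes in $L^2$, as well as all norms in the definition of a weak solution. For $\ln u_0$ in case
$\gamma=1$ we also use Poincar\'e's inequality and the conserved mean of $u_0$.

By Propositions~\ref{sep} and~\ref{hold}, a subsequence converges locally uniformly on $(0,\infty)\times\bar\Omega$, and
$u_0^k$ is bounded below for $t\ge\tau$. So the fields converge to those of the limit $u$, and the fluxes converge weakly in
$L^2((0,T)\times\Omega)$ to \eqref{flux}. Thus $u$ is a global weak solution.
\medskip

\noindent{\bf Proof of (c).} By Proposition~\ref{sep}, all weak solutions take values in one set $\Sigma_\delta$ from $t=0$ on.
In particular they are continuous in time with values in $L^2$. Let $y_0\in\bar\Omega$, and use \eqref{cacc} with
$a=\uin(y_0)$ and $\zeta=e^{-|y-y_0|/r}$. Gronwall's lemma gives
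\[
\sup_{t\le r^2}\ r^{-N}\!\int\zeta^2|u-a|^2\le Cr^{-N}\!\int\zeta^2|\uin-a|^2+Cr^2 .
\]
The right-hand side tends to zero as $r\to0$, uniformly in $y_0$. The same is therefore true of $\Ex((r^2,y_0),r)$.
Lemma~\ref{epsreg} now shows that $u(t)\to\uin$ uniformly. Since it applies for all $y_0$, it also bounds
$r^\alpha[u]_\alpha$, and hence $r^\alpha[\f]_\alpha$, on $[\frac34r^2,r^2]\times\bar\Omega$. Under parabolic rescaling to
unit size, $\f$ is multiplied by $r$. The Schauder estimate for $u-a$ thus yields
\begin{equation}\label{grad}
\varepsilon(T):=\sup_{0<t\le T}\ t\,\big(1+\|\nabla u(t)\|_\infty^2\big)\to0\quad\mbox{ as }T\to0 .
\end{equation}

Let $\tilde u$ be a second weak solution, with fluxes $\tilde\J$ and potential $\tilde\phi$. Put $v=\tilde u-u$ and
$R=h'(\tilde u)-h'(u)-h''(u)v$. For $t>0$,
\[
\frac d{dt}\int h(\tilde u|u)=\int\nabla\big(h'(\tilde u)-h'(u)\big):(\tilde\J-\J)+\int\nabla R:\J .
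\]
With $M=1+\|\nabla u\|_\infty$ we have $|\J|\le CM$ and
\begin{align*}
&\nabla\big(h'(\tilde u)-h'(u)\big)=h''(\tilde u)\nabla v+O(M|v|),\qquad |\nabla R|\le C\big(|v||\nabla v|+M|v|^2\big),\\
&\tilde\J-\J=-A(\tilde u)\nabla v+O\big(M|v|+|\nabla(\tilde\phi-\phi)|\big).
\end{align*}
Moreover $\|\nabla(\tilde\phi-\phi)\|_2\le C\|v\|_2$. Lemma~\ref{ent} and Young's inequality give
\begin{equation}\label{rel}
\frac d{dt}\int h(\tilde u|u)+\frac\kappa2\|\nabla v\|_2^2\le CM^2\|v\|_2^2 .
\end{equation}
Since $M^2$ need not be integrable at $t=0$, we introduce
\[
X=\int_0^T\|\nabla v\|_2^2\,dt,\qquad Y=\int_0^T\|v\|_2^2\,\frac{dt}t,\qquad Z=\int_0^T\|\tilde\J-\J\|_2^2\,dt .
\]
Here $X$ and $Z$ are finite. Testing the equation for $v$ on $(0,t)$ with the fixed function $v(t)$ gives
\[
\|v(t)\|_2^2\le\|\nabla v(t)\|_2\int_0^t\|\tilde\J-\J\|_2\,ds .
\]
By Hardy's inequality, $Y\le2\sqrt{XZ}<\infty$. From \eqref{rel} we get $X\le C\varepsilon(T)Y$, and the formula for
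$\tilde\J-\J$ gives $Z\le C(X+\varepsilon(T)Y)$. Hence $Y\le C\varepsilon(T)Y$, and \eqref{grad} forces $v=0$ on a short
initial interval. Afterwards $M$ is bounded, and Gronwall's lemma applies to \eqref{rel}.
\medskip

\noindent{\bf Proof of (d).} For $t\ge1$, part (a) gives
\begin{equation}\label{dF}
\frac d{dt}\mathcal F(u)=-\sum_i\int_\Omega D_iu_0^{1-\gamma}u_i|\nabla\mu_i|^2\le-c\,\|\nabla\mu\|_2^2 .
\end{equation}
Since $\mathcal F$ is bounded below, there are $t_k\to\infty$ such that $u(t_k)$ converges smoothly to a positive state
$u^\infty$ with constant $\mu_i$. The electrostatic part of $\mathcal F$ is a nonnegative quadratic form, and $G''\ge I$. Hence
\[
\mathcal F(v)-\mathcal F(u^\infty)\ge\tfrac12\|v-u^\infty\|_2^2
\]
for every state $v$ with the same mean values. So $u^\infty$ is the unique minimizer. By convexity and Poincar\'e's inequality,
\[
\mathcal F(u)-\mathcal F(u^\infty)\le\int_\Omega\mu\cdot(u-u^\infty)\le C\|\nabla\mu\|_2\,\|u-u^\infty\|_2 .
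\]
The two inequalities give $\mathcal F(u)-\mathcal F(u^\infty)\le C\|\nabla\mu\|_2^2$. With \eqref{dF} we obtain exponential decay in
$L^2$. Interpolation with the bounds from (a) gives decay in $C^k$. \hfill$\Box$

\section{Final Remarks}
The assumption $m_i>0$ for $i\ge1$ is no restriction, since a species with zero mass can be omitted. The assumption
$m_0>0$ cannot be dropped: for $\gamma=0$, every measurable state with $u_0\equiv0$ is a stationary weak solution.
By Theorem~1, any positive amount of solvent, however it is distributed, makes the mixture smooth at once.

Proposition~\ref{sep} is insensitive to incompressible convection. Add $u_i{\bf v}$ to the fluxes, where ${\bf v}\in L^2$ is
solenoidal and tangential to the boundary. Since $\ell(e^\theta)\cdot u=1$ on $S$, the additional term in \eqref{dPhi0} is
$\int_\Omega{\bf v}\cdot\nabla e^{a+\psi}=0$. The lower bound for the solvent fraction therefore holds with the same
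constant if the mixture is transported by a weak solution of the Navier-Stokes equations.

Some questions are not answered here. For initial data which are discontinuous or touch saturation, we obtain
existence, smoothness and convergence, but not uniqueness. Mixed boundary conditions, as used for ion channels,
are not covered. Finally, the identity \eqref{left} relies on the equal size of all particles, so mixtures with
different ionic volumes require another argument.

\end{document}
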